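\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{conjecture}[lemma]{Conjecture}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\title{Full transversals in Latin arrays with more than $n$ symbols}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Latin array of order $n$ is an $n\times n$ array in which no row or column repeats a symbol. Keevash, Pokrovskiy, Sudakov and Yepremyan showed that $O(n\log n/\log\log n)$ distinct symbols force a full transversal, and Montgomery lowered this to $250n$. We prove that for large $n$ already $n+1$ symbols suffice, with exactly one exception: the addition table of $\Z_2^k$ with the rows and columns of a subgroup of order two deleted. This determines the threshold for all large even $n$ and disproves a conjecture of Akbari and Alipour. It also shows that every large Latin square has a transversal of order $n-1$ which avoids any prescribed row and column. This strengthens Montgomery's theorem on the Ryser--Brualdi--Stein conjecture and gives a short new proof of it. The main tool is an absorber for all vertex sets that are short signed sums of edges.
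\end{abstract}

\section{Introduction}

A \emph{Latin array} of order $n$ is an $n\times n$ array of symbols with no repetition in any row or column. It is a \emph{Latin square} if it uses exactly $n$ symbols. A \emph{transversal} is a set of cells with distinct rows, columns and symbols, and it is \emph{full} if it has $n$ cells. For even $n$ the addition table of $\Z_n$ has no full transversal. The central problem of the subject, due to Ryser, Brualdi and Stein \cite{Ryser,BR,Stein}, asks whether anything worse can happen.

\begin{conjecture}\label{conj}
A Latin square of order $n$ always contains a transversal with $n-1$ cells, and contains a full transversal when $n$ is odd.
\end{conjecture}

Transversals of order $n-\sqrt n$ were found in \cite{BVW,Wool}, and of order $n-O(\log^2n)$ by Hatami and Shor \cite{HS}. Keevash, Pokrovskiy, Sudakov and Yepremyan \cite{KPSY} reached $n-O(\log n/\log\log n)$. Montgomery \cite{Mont} then obtained $n-1$ for all large $n$.

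These bounds are closely tied to a question of Akbari and Alipour \cite{AA}. Let $\ell(n)\ge n$ be the least integer such that every Latin array of order $n$ with at least $\ell(n)$ symbols has a full transversal. Akbari and Alipour conjectured that $\ell(n)\le n^2/2$ for $n\ge3$, and also that $\ell(n)-n$ is unbounded (see \cite{BHWWW}). The upper bound on $\ell(n)$ has been lowered from $cn^2$ \cite{BN,BHWWW} to $n^{2-\eps}$ \cite{KY,MPS}, and then to $O(n\log n/\log\log n)$ in \cite{KPSY}, where it is noted that this bound implies the main theorem of that paper. The current record for large $n$ is Montgomery's $250n$ \cite{Mont}, and he raised the possibility that $n+1$ is enough.

One example from \cite{AA} stands in the way. For $k\ge3$, take a non-zero $b\in\Z_2^k$, and let $L_k$ be the addition table of $\Z_2^k$ without the rows and columns labelled $0$ and $b$. This array has order $2^k-2$ and contains all $2^k$ symbols. The symbols of a full transversal would sum to $b+b=0$. The two unused symbols would then also sum to $0$, and so would be equal, which is impossible. M\"uyesser and Pokrovskiy \cite{MP} proved that there is no other large example among subarrays of group tables. We prove this for all Latin arrays. Two arrays are \emph{isotopic} if they differ by permuting rows, permuting columns and renaming symbols.

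\begin{theorem}\label{main}
There is an $n_0$ such that every Latin array of order $n\ge n_0$ with more than $n$ symbols has a full transversal, unless $n=2^k-2$ and the array is isotopic to $L_k$.
\end{theorem}

\begin{corollary}\label{threshold}
Let $n$ be large. If $n+2$ is a power of two, then $\ell(n)=n+3$. For every other even $n$ we have $\ell(n)=n+1$, and for odd $n$ we have $\ell(n)\le n+1$. In particular, $\ell(n)-n$ is bounded.
\end{corollary}

Deleting a row and a column from a large Latin square of order $n$ leaves an array of order $n-1$ with exactly $n$ symbols. This is never an $L_k$, so Theorem~\ref{main} gives the following.

\begin{corollary}\label{near}
Let $n$ be large. For every Latin square of order $n$, every row $r$ and every column $c$, there is a transversal of order $n-1$ which avoids both $r$ and $c$.
\end{corollary}

This is best possible, since in the table of $\Z_n$ the missing row and column determine the missing symbol. The closest earlier statement is in the work of Bowtell, Montgomery, M\"uyesser and Pokrovskiy \cite{BMMP}, who adapt \cite{Mont} to pseudorandom arrays with one more row than columns. That corresponds to prescribing only one of $r$ and $c$. Our proof uses no result from \cite{Mont} or \cite{BMMP}.

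We do not settle the second half of Conjecture~\ref{conj}. By Theorem~\ref{main}, for large odd $n$ it is equivalent to $\ell(n)=n$.

\subsection{Proof ideas}

\subsubsection*{Matchings and short sums of edges}
View the rows, columns and symbols as vertices and the cells as edges of a $3$-uniform hypergraph. Transversals are then matchings. We use the absorption method \cite{RRS}: we reserve a set $W$ such that both $W$ and $W\cup X$ have perfect matchings, where $X$ is what an almost perfect matching leaves over. In the table of an abelian group this is possible only when $X$ has sum zero, and absorbers for zero-sum sets were built in \cite{MP}. Montgomery \cite{Mont} deals with a general Latin square by extracting an approximate algebraic structure from it. We replace ``zero-sum'' by a condition that makes sense in any hypergraph: the indicator vector of $X$ should be a short signed sum of edges.

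\subsubsection*{Absorbers and the last symbol}
The proof has four steps.
\begin{itemize}
\item[(S1)] After deleting a few vertices, every short signed sum of edges has many disjoint absorbers. This comes from Janzer's method for finding conflict-free cycles \cite{Jan}, which is also used to build gadgets in \cite{BMMP}.
\item[(S2)] Modulo short sums, $O(\log n)$ vertices generate everything, and their relations have $O(\log^2n)$ generators. Both facts follow from the standard dissociated-set argument of additive combinatorics. They let us build one absorber which serves all short sums.
\item[(S3)] The matching theorem of \cite{KPSY} leaves $O(\log n)$ vertices uncovered. Modulo a short sum, they equal a vector $\sigma$ of bounded size.
\item[(S4)] We choose the unused symbols so that they cancel $\sigma$. With one spare symbol, the symbol we need may be missing or in use, and Hall's theorem gets around this. With two spare symbols, failure forces the array to be $L_k$.
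\end{itemize}

\section{Preliminaries}

Throughout, $n$ is sufficiently large, $\lambda=\lceil\log n\rceil$ with the natural logarithm, and implied constants are absolute. A \emph{$3$-graph} is a tripartite $3$-uniform hypergraph in which any two vertices lie in at most one edge. Its parts are called rows, columns and symbols. It is \emph{$\delta$-complete} if each part has at most $(1+\delta)n$ vertices and each degree is at least $(1-\delta)n$. A set is \emph{matchable} if it is the vertex set of a matching. An \emph{absorber} for $X$ is a set $W$, disjoint from $X$, such that $W$ and $W\cup X$ are both matchable.

We identify vertices, edges and vertex sets of a $3$-graph $G$ with their indicator vectors in $\Z^{V(G)}$, and write $|x|$ for the $\ell_1$-norm. A vector is \emph{balanced} if its sums over the three parts agree. Let $\|x\|_G$ be the least $t$ such that $x=\pm e_1\pm\dots\pm e_t$ for edges $e_i$ of $G$, with repetitions allowed, and let $\|x\|_G=\infty$ if there is no such $t$. This satisfies the triangle inequality, and $|x|\le3\|x\|_G$.

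\subsection{Matching tools}
We quote three results.

\begin{theorem}[{\cite[Theorem 4.1]{KPSY}}]\label{kpsy}
Fix $\eps>0$. For large $n$, an $n^{-\eps}$-complete $3$-graph with equally many rows and columns, and with at least $\lambda$ more symbols than rows, has a matching covering all rows and columns.
\end{theorem}

This is the case $p=1$, $H=G$ of the cited theorem. Its typicality hypothesis holds because the bipartite graph between any two parts is nearly complete, and it requires only $O(\log n/\log\log n)$ spare colours.

\begin{theorem}[\cite{MPS}; see {\cite[Theorem 5.1]{KPSY}}]\label{mps}
There is an $\alpha\in(0,1/2)$ such that the following holds for large $n$ and $\eps=n^{-\alpha}$. A Latin array of order $n$ has a full transversal if at most $(1-\eps)n$ of its symbols appear more than $(1-\eps)n$ times.
\end{theorem}

\begin{lemma}[{\cite[Lemma 5.2]{KPSY}}]\label{small}
Let $n\ge3d+12$. Suppose a set of cells in a Latin array of order $n$ has at least $d$ cells in every row and column, and at most $n/12$ cells with any one symbol. Then it contains a transversal of order at least $3d/2$.
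\end{lemma}

\subsection{Walks}
The next lemma and its proof are due to Janzer \cite{Jan}. We include the argument because we need it for multigraphs.

\begin{lemma}\label{janzer}
Let $\Gamma$ be a bipartite multigraph with $N$ vertices, average degree $d$ and maximum degree $\Delta$. Suppose a symmetric relation on its edges is such that, for every edge $g$ and vertex $y$, at most $s$ edges at $y$ are related to $g$. If $k\ge2$ and $d^2>4k^3s\Delta N^{1/k}$, then $\Gamma$ has a closed walk of length $2k$ in which no two positions carry related edges.
\end{lemma}

\begin{proof}
Let $A$ be the adjacency matrix and $h_j=\operatorname{tr}A^{2j}=\sum_{x,y}A^j(x,y)^2$. Let $\mathcal P$ be the set of walks $y_0g_1y_1\dots g_{k+1}y_{k+1}$ in which $g_1$ is related to a later edge. If the lemma fails, every closed walk of length $2k$ has a rotation which begins with a member of $\mathcal P$. Hence $h_k\le2k\sum_{\mathcal P}A^{k-1}(y_{k+1},y_0)$, and the Cauchy--Schwarz inequality gives
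\[
h_k^2\le4k^2\sum_{\mathcal P}A^k(y_1,y_{k+1})\cdot\sum_{\mathcal P}\frac{A^{k-1}(y_{k+1},y_0)^2}{A^k(y_1,y_{k+1})}\le4k^2\cdot ks\,h_k\cdot\Delta h_{k-1}.
\]
In the first sum, each walk from $y_1$ to $y_{k+1}$ allows at most $ks$ choices of $g_1$. In the second, summing over these walks cancels the denominator. The eigenvalues of $A$ give $h_k\ge d^{2k}$ and, by H\"older's inequality, $h_{k-1}\le N^{1/k}h_k^{1-1/k}$. So $d^2\le h_k^{1/k}\le4k^3s\Delta N^{1/k}$, a contradiction.
\end{proof}

Now let $G$ be a $\delta$-complete $3$-graph. The \emph{walk} from $y_0$ with \emph{labels} $u_1,\dots,u_t$ is the sequence $y_0,\dots,y_t$ in which $\{y_{j-1},u_j,y_j\}$ is an edge for each $j$. We always take $u_j$ outside the part of $y_{j-1}$. For fixed labels, the walk exists for all but $2t\delta n$ vertices $y_0$ of the starting part, and each $y_j$ is an injective function of $y_0$. The alternating sum of its edges is
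\begin{equation}\label{alt}
y_0+z+(-1)^{t-1}y_t,\qquad\text{where } z=u_1-u_2+\dots+(-1)^{t-1}u_t.
\end{equation}

\begin{lemma}\label{solve}
Let $P,P'$ be parts of a $\delta$-complete $3$-graph $G$, possibly equal, and let $\eta,\eta'\in\{\pm1\}$ and $t\ge1$. Suppose that $|x|\le t$ and that $x+\eta y+\eta'y'$ is balanced for $y\in P$, $y'\in P'$. Then there is an injection $\phi$ into $P'$, defined on all but $O(t\delta n)$ vertices of $P$, with $\|x+\eta y+\eta'\phi(y)\|_G=O(t)$.
\end{lemma}

\begin{proof}
We may take $\eta=1$. One can get from $P$ to $P'$ in at most three steps, with either parity. Choose such labels so that the last sign in \eqref{alt} is $\eta'$, and let $z$ be their alternating sum. Then $x-z$ is balanced. After subtracting $O(t)$ signed copies of one edge, it is a sum of $O(t)$ differences $v-v'$, each with $v,v'$ in a common part. For each difference, put at the front the labels $v,v'$ if $v\notin P$, and the labels $u,v',v,u$ with any $u\notin P$ if $v\in P$. Such a block has even length, leads from $P$ to $P$, and adds $v-v'$ to $z$. Let $\phi(y)$ be the end of the resulting walk from $y$, and apply \eqref{alt}.
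\end{proof}

\section{Absorbers and their properties}

Call a $3$-graph $G$ \emph{$f$-flexible} if the following holds whenever $|B|+70\lambda t\le f$: every set $X\subseteq V(G)$ with $\|X\|_G\le t$ has an absorber in $G$ which has size at most $70\lambda t$ and is disjoint from $B$. The goal of this section is the following lemma.

\begin{lemma}[Main absorption lemma]\label{flex}
Let $H$ be $0.01$-complete and $9\le f\le n^{0.8}$. Then $H$ can be made $f$-flexible by deleting at most $2f\lambda^4$ vertices.
\end{lemma}

We first treat one small configuration and then reduce the general case to it.

\subsection{Claws have many absorbers}
A \emph{claw} consists of an edge, its \emph{centre}, and three pairwise disjoint edges that each meet the centre in one vertex. Its \emph{tips} are the six vertices outside the centre, two in each part. The centre is an absorber for the tips, and we want many more.

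\begin{lemma}\label{claw}
With $H$ and $f$ as in Lemma~\ref{flex}, one can delete at most $2f\lambda^4$ vertices so that the remaining $3$-graph has the following property. For every claw and every set $B$ with $|B|\le f$, the tips have an absorber of size at most $60\lambda$ which is disjoint from $B$.
\end{lemma}

\begin{proof}
Put $H_1=H$. If $H_i$ fails the property, choose a claw $K_i$ with tips $X_i$ and a set $B_i$ which witness this, and let $H_{i+1}=H_i-(V(K_i)\cup B_i)$. It suffices to show that the process stops in fewer than $m=\lambda^4$ steps. Suppose not, and let $H'=H_{m+1}$, which has lost $o(n)$ vertices.

For $i\le m$, an \emph{$i$-trial} consists of a symbol $y_0$, a column $a$ and two edges $e,e'$, all in $H'$. It determines labels $u_1,\dots,u_{14}$ as follows. We set $u_1=u_{14}=a$. The labels $u_2,\dots,u_{13}$ are cyclically a column, a row and a symbol, and
\[
\{u_2,u_4,\dots,u_{12}\}=X_i,\qquad\{u_3,u_7,u_{11}\}=e,\qquad\{u_5,u_9,u_{13}\}=e',
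\]
with $X_i$ taken in a fixed order. Consider the walk $y_0,\dots,y_{14}$ in $H$ with these labels. Its ends are symbols, and $y_1,\dots,y_{13}$ are cyclically a row, a symbol and a column. The trial is \emph{good} if this walk exists and stays in $H'$, and if $y_0,\dots,y_{14}$, $a$ and the six vertices of $e,e'$ are distinct, except that we allow $y_1=y_{13}$ and $y_0=y_{14}$. These two equalities are equivalent.

\begin{claim}
For each $i$, at least half of the $i$-trials are good.
\end{claim}
\begin{proof}
Choose a trial uniformly at random. For fixed labels, at most $0.28n+o(n)$ starting symbols give a walk which fails to exist or leaves $H'$, while $H'$ has at least $0.98n$ symbols. With probability $1-O(1/n)$, the vertices of $a,e,e'$ are distinct and no $y_j$ equals one of them.

It remains to bound the probability that $y_j=y_k$, where $j<k$ and $(j,k)\ne(1,13),(0,14)$. We claim that one of $u_{j+1},\dots,u_k$ is \emph{free}, meaning that given the others it takes any particular value with probability $O(1/n)$. If $j=0$ or $k=14$, then $a$ occurs exactly once among these labels and is free. Otherwise $k-j\in\{3,6,9\}$, since $y_j$ and $y_k$ lie in the same part. The labels then include between one and five consecutive terms of $u_3,u_5,\dots,u_{13}$. These terms alternate between $e$ and $e'$, so one of the two edges contributes exactly one or two labels, and such a label is free.

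Given a vertex $y$ and the other labels, at most one value of a free label $u_l$ leads from $y_j=y$ back to $y_k=y$, because $y_{l-1}$ and $y_l$ are already determined. So the expected number of such $y$ is $O(1)$. Since $y_j$ is an injective function of $y_0$, we get $y_j=y_k$ with probability $O(1/n)$.
\end{proof}

Write $g_j=\{y_{j-1},u_j,y_j\}$. Suppose a good $i$-trial has $y_1=y_{13}$. Then $\{y_1,\dots,y_{12}\}\cup e\cup e'$ is an absorber for $X_i$, as shown by the matchings $g_3,g_5,\dots,g_{13}$ and $g_2,g_4,\dots,g_{12},e,e'$. This contradicts the choice of $K_i$ and $B_i$.

So in each good trial the \emph{ends} $y_0,y_{14}$ are distinct and lie outside the \emph{interior} $I=\{y_1,\dots,y_{13},a\}\cup e\cup e'$, which has $20$ vertices. Using the odd-indexed $g_j$, or the even-indexed $g_j$ together with $e,e'$, we see that
\begin{equation}\label{link1}
I\cup\{y_0\}\quad\text{and}\quad I\cup X_i\cup\{y_{14}\}\quad\text{are matchable.}
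\end{equation}
Adding the three outer edges of $K_i$ in the first case, and its centre in the second, shows that
\begin{equation}\label{link2}
I\cup V(K_i)\cup\{y\}\quad\text{is matchable for each end }y.
\end{equation}

Given a set $Y$ of symbols of $H'$, call a good trial a \emph{link} if its ends lie in $Y$ and its interior avoids $Y$. For a uniformly random $Y$ this has probability at least $2^{-22}$, so we can fix a $Y$ with $\Omega(mn^6)$ links. Form a bipartite multigraph $\Gamma$ on two copies of $Y$, in which each link joins the first copy of $y_0$ to the second copy of $y_{14}$. A link is determined by $i,a,e,e'$ and either end, so $\Gamma$ has maximum degree $O(mn^5)$ and average degree $\Omega(mn^5)$.

Call two links related if they have the same index $i$ or their interiors meet. At a given vertex of $\Gamma$, there are $O(n^5)$ links with a given index. There are also only $O(mn^4)$ links with a given vertex $v$ in the interior. This is clear when $v\in\{a\}\cup e\cup e'$. When $v=y_j$, the data $i,e,e',v$ determine $y_1$ and $y_{13}$, and so, with the given end, they determine $a$. Thus Lemma~\ref{janzer} applies with $s=O(n^5)$ and $k=\lambda$, because $m/\lambda^3\to\infty$. It gives a closed walk of $2\lambda$ pairwise unrelated links. Identifying the two copies of $Y$, we find among them a cycle on $Y$, possibly of length two.

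Let $i$ be the least index on this cycle. Let $W$ consist of the vertices of the cycle, the interiors of its links, and the sets $V(K_j)$ for its indices $j\ne i$. These pieces are disjoint, $|W|\le2\lambda(1+20+9)$, and $W\subseteq V(H_{i+1})$. Orient the cycle and let each link take the end to which it points. By \eqref{link1} and \eqref{link2}, one orientation shows that $W$ is matchable and the other shows that $W\cup X_i$ is matchable. This contradicts the choice of $K_i$ and $B_i$.
\end{proof}

\subsection{From claws to short sums}

\begin{proof}[Proof of Lemma~\ref{flex}]
Let $G$ be given by Lemma~\ref{claw}, and write $X$ as a signed sum of at most $t$ edges, which we call terms. For each vertex $v$, let $a_v$ be the number of positive terms containing it. The number of negative terms containing $v$ is $a_v-1$ if $v\in X$, and $a_v$ otherwise. For each $v$, choose $a_v$ pairs that each form an edge with $v$. As degrees are at least $0.98n$, we can make all these pairs disjoint from each other, from the terms and from $B$.

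Distribute the pairs of $v$ in two ways. First give one to each positive term containing $v$. Then, separately, give one to each negative term containing $v$, and give the last to $v$ itself if $v\in X$. The three pairs received by a term are the tips of a claw centred at that term. By Lemma~\ref{claw}, we can choose absorbers for these sets of tips one at a time, each avoiding $B$, the terms, the pairs and the earlier absorbers.

Let $W$ be the union of the pairs and the absorbers, so $|W|\le6t+60\lambda t$. The first distribution shows that $W$ is matchable, and the second shows that $W\cup X$ is matchable.
\end{proof}

\section{Perfect matchings in nearly complete hypergraphs}

We now combine the absorbers with Theorem~\ref{kpsy} to prove the technical result behind Theorem~\ref{main}. A $3$-graph has \emph{surplus} $p$ if it has equally many rows and columns, and $p$ more symbols than rows.

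\begin{theorem}\label{tech}
Let $H$ be $0.01$-complete, with at most $n+\lambda$ vertices in each part and at least $n^2-\lambda^2n$ edges. Then there are a $3$-graph $G$, obtained by deleting at most $\lambda^{17}$ vertices of $H$, and a set $W\subseteq V(G)$ with $|W|\le n^{0.8}$, such that the following hold.
\begin{itemize}
\item[(a)] The conclusion of Lemma~\ref{solve} holds for $G$ with $\delta=n^{-0.1}$.
\item[(b)] Suppose that $T_0\subseteq V(G)\setminus W$, that $|T_0|\le\sqrt n$, and that $G-T_0$ has surplus $p\in\{0,1,2,3\}$. Then there is a vector $\sigma$ with $|\sigma|\le5$ such that $V(G)-T_0-\sigma$ is an integer combination of edges of $G$. Moreover, $G-T$ has a perfect matching for every $T\subseteq V(G)$ with
\[
|T\triangle T_0|<50\qquad\text{and}\qquad\|\sigma+T_0-T\|_G\le2\lambda.
\]
\end{itemize}
\end{theorem}

We use Lemma~\ref{flex} at two scales. The first deletes very few vertices and supplies few absorbers, and the second deletes many and supplies many.

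Apply the lemma with $f=\lambda^{12}$ to get $G$. This has minimum degree at least $0.98n$ and at least $n^2-\lambda^{18}n$ edges, so only $O(\lambda^{18}n^{0.15})$ of its vertices have degree below $n-n^{0.85}$. Delete these and apply the lemma with $f=n^{0.8}$ to get $G'$. Then $|V(G)\setminus V(G')|\le n^{0.85}$. Also $G'$ is $n^{-0.1}$-complete, and remains so after deleting another $O(n^{0.85})$ vertices.

\begin{lemma}\label{universal}
There are disjoint sets $W_1,\dots,W_{50}\subseteq V(G)$, each of size at most $n^{0.7}$, such that $W_i$ is an absorber for every $X\subseteq V(G)\setminus W_i$ with $\|X\|_G\le\lambda^2$.
\end{lemma}

\begin{proof}
\emph{Generators.} Let $U\subseteq V(G')$ be maximal such that every non-zero $y\in\{0,\pm1\}^U$ has $\|y\|_{G'}>\lambda^2$. By maximality, each $v\in V(G')$ has a vector $w_v\in\{0,\pm1\}^U$ with $\|v-w_v\|_{G'}\le\lambda^2$.

We claim that $|U|<3\lambda$. Otherwise take $U'\subseteq U$ of size $3\lambda$, and fix a row $r_0$, a column $c_0$ and a symbol $s_0$ of $G'$. By Lemma~\ref{solve}, for each $I\subseteq U'$ there are symbols $s,s'$ with
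\[
\|I-ar_0-bc_0-cs_0+s-s'\|_{G'}=O(\lambda),
\]
where $a,b,c$ count the rows, columns and symbols in $I$. There are $O(\lambda^3n^2)<2^{3\lambda}$ possible tuples $(a,b,c,s,s')$. So two different sets $I,J$ share a tuple, and $\|I-J\|_{G'}=O(\lambda)$, a contradiction.

\emph{Relations.} Let $\mathcal N=\{y\in\Z^U:\|y\|_G\le\lambda^5\}$, and let $\mathcal Y$ be a maximal subset of $\mathcal N$ with distinct subset sums. Every vector in $\mathcal N$ is a combination of $\mathcal Y$ with coefficients in $\{0,\pm1\}$. Its entries are at most $\lambda^5$ in absolute value, and $2^{\lambda^2}>(2\lambda^7+1)^{3\lambda}$, so $|\mathcal Y|<\lambda^2$.

\emph{Tokens.} A \emph{negative token} for $v\in V(G')$ is a pair $P$ forming an edge of $G'$ with $v$, so that $\|P+v\|_{G'}\le1$. A \emph{positive token} for $v$ is the union $Q$ of disjoint negative tokens for $a$ and $b$, where $\{v,a,b\}$ is an edge of $G'$, so that $\|Q-v\|_{G'}\le3$.

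We describe one set $W_i$. Each step is carried out for all fifty sets before the next step begins, always on previously unused vertices.
\begin{enumerate}
\item Greedily choose disjoint tokens arranged in $\lambda^3$ \emph{slots}, each slot having $\lambda^5$ positive and $\lambda^5$ negative tokens for every $u\in U$. For $y\in\Z^U$ with entries in $[-\lambda^5,\lambda^5]$, form $Q_j(y)$ by taking from slot $j$, for each $u$, exactly $|y(u)|$ tokens for $u$ with the sign of $y(u)$. Then $\|Q_j(y)-y\|_{G'}\le3|y|$.
\item Choose an absorber for each of the sets $Q_j(y)$ and $Q_j(-y)$ with $y\in\mathcal Y$. There are at most $2\lambda^5$ such sets $Q$, and each has $\|Q\|_G\le10\lambda^5$. Steps 1 and 2 use $O(\lambda^{11})$ vertices in all, so this is possible because $G$ is $\lambda^{12}$-flexible.
\item Choose $Z\subseteq V(G')$ with $|Z|\le4n^{0.6}$ such that every vertex of $G$ lies in at least $n^{0.1}$ edges whose other two vertices are in $Z$. By Chernoff's bound, a random set of density $n^{-0.4}$ among the unused vertices works. Choose disjoint negative tokens $P_z$ for $z\in Z$.
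\item Choose an absorber for each set $P_z\cup Q_j(w_z)$, and for each union of a positive and a negative token from step 1 for the same $u$. There are $O(n^{0.6}\lambda^3)$ such sets $Q$, and each has $\|Q\|_{G'}\le2\lambda^2$. This is possible because $G'$ is $n^{0.8}$-flexible.
\end{enumerate}
Let $W_i$ consist of all the vertices chosen, so $|W_i|=O(n^{0.6}\lambda^6)$.

\emph{Absorbing $X$.} Let $X$ be as in the statement, possibly empty. Then $|X|\le3\lambda^2$. Cover $X$ by disjoint edges whose other vertices form a set $Z'\subseteq Z$. We have $|Z'|\le6\lambda^2$ and $\|Z'\|_G\le4\lambda^2$. Hence $y=\sum_{z\in Z'}w_z$ satisfies $\|y\|_G\le4\lambda^2+6\lambda^4$ and lies in $\mathcal N$. Write $-y=y_1+\dots+y_l$, with $l<\lambda^2$ and each $y_h\in\pm\mathcal Y$.

Assign different slots $j$ to the vertices $z\in Z'$ and to the vectors $y_h$, and absorb the corresponding sets $P_z\cup Q_j(w_z)$ and $Q_j(y_h)$. For each $u\in U$, this uses equally many positive and negative tokens from step 1, so the remaining ones can be absorbed in pairs. Finally, use the edge $P_z\cup\{z\}$ for each $z\in Z\setminus Z'$, and match each unused absorber by itself. This shows that $W_i\cup X$ is matchable.
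\end{proof}

\begin{proof}[Proof of Theorem~\ref{tech}]
Let $W=W_1\cup\dots\cup W_{50}$. Every vertex of $G$ lies in an edge whose other two vertices are in $G'$. So any $x$ can be replaced by a vector $x'$ on $G'$ with $|x'|\le2|x|$ and $\|x-x'\|_G\le|x|$. Applying Lemma~\ref{solve} in $G'$ gives (a).

For (b), work in $G-(T_0\cup W)$, and greedily cover its vertices outside $G'$ by disjoint edges. What remains has surplus $p$ and is $n^{-0.1}$-complete. Set aside $\lambda$ rows and $\lambda$ columns and apply Theorem~\ref{kpsy}. Adding a perfect matching of each $W_i$, we obtain a matching $M$ of $G-T_0$ which leaves uncovered a set $X_0$ of $\lambda$ rows, $\lambda$ columns and $\lambda+p$ symbols. By (a), there are symbols $s_0,s,s'$ such that $\sigma=ps_0+s-s'$ satisfies $\|X_0-\sigma\|_G=O(\lambda)$. This proves the first assertion.

Given $T$, choose a $W_i$ disjoint from it. Remove from $M$ the edges inside $W_i$ and the set $M^*$ of edges meeting $T$, noting that $|M^*|<50$. The uncovered vertices outside $T\cup W_i$ form the set
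\[
X=X_0+T_0-T+\sum_{e\in M^*}e.
\]
Thus $\|X\|_G=O(\lambda)$, and $W_i\cup X$ is matchable by Lemma~\ref{universal}.
\end{proof}

\section{Transversals in Latin arrays}

In this section we prove Theorem~\ref{main}. Let $L$ be a Latin array of order $n$ with more than $n$ symbols and no full transversal, viewed as a $3$-graph. A \emph{line} is a row or a column. A symbol, or a cell containing it, is \emph{rare} if the symbol appears fewer than $n/\lambda^{100}$ times, and \emph{common} otherwise. Let $n+q$ be the number of common symbols, and let $\nu$ be the largest size of a matching of rare cells. We first show that $L$ is very close to a Latin square, by an argument modelled on \cite[Section 5]{KPSY}.

\begin{lemma}\label{reduce}
We have $1\le q+\nu<\lambda$ and $\nu\le3\lambda$.
\end{lemma}

\begin{proof}
Let $\eps=n^{-\alpha}$ be as in Theorem~\ref{mps}. Call a symbol \emph{large} if it appears more than $(1-\eps)n$ times, and \emph{small} otherwise. Let $n-t$ be the number of large symbols. Then $-2\eps n\le t<\eps n$, and at most $2\eps n^2$ cells have small symbols.

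We claim that every matching $N$ with only small symbols has fewer than $t+\lambda$ cells. Suppose not. We may assume $|N|\le2\eps n$. At most $4\sqrt\eps n$ lines contain more than $\sqrt\eps n$ small symbols, and we extend $N$ greedily to cover them. Delete the vertices of the extended matching and all small symbols. The remaining $3$-graph is $11\sqrt\eps$-complete and has surplus at least $|N|-t\ge\lambda$. Theorem~\ref{kpsy} now completes a full transversal, a contradiction.

Start with a matching of $\nu$ rare cells, and greedily add one cell for each of the $q+t\ge0$ symbols that are small and common. This is possible because, by the claim, the matching always has fewer than $2\eps n$ cells. Hence $\nu+q+t<t+\lambda$.

If $q\ge0$, the remaining assertions are immediate, since $L$ has a rare symbol when $q=0$. If $q<0$, every line has at least $-q$ rare cells, where $-q\le t<\eps n$. Lemma~\ref{small} gives $\nu\ge-3q/2$, so $0<\nu/3\le q+\nu<\lambda$.
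\end{proof}

Every rare cell meets a largest rare matching. Hence there are at most $7\lambda n$ rare cells, and
\begin{equation}\label{rare}
\text{a set of cells in distinct rows and distinct columns has at most $4n/\lambda^{99}$ rare cells.}
\end{equation}

\subsection{Setting up}
Call a line \emph{heavy} if it has at least $n/2$ rare cells. We distinguish four cases, and in each we use Lemma~\ref{reduce} to choose a matching $N_0$ of rare cells.
\begin{itemize}
\item[A.] Some line $\ell$ is heavy. Choose $N_0$ avoiding $\ell$, with $q+|N_0|\ge0$.
\item[B.] No line is heavy, $q\ge2$ and $q+\nu\ge3$. Choose $N_0$ with $q+|N_0|\ge3$.
\item[C.] No line is heavy and $q\le1$. Choose $N_0$ with $q+|N_0|=1$.
\item[D.] We have $q=2$ and $\nu=0$. Let $N_0=\emptyset$.
\end{itemize}
The $3$-graph of common cells has $O(\lambda)$ vertices of degree below $0.995n$. Delete these and the lines of $N_0$, and apply Theorem~\ref{tech} to the result to obtain $G$ and $W$. Call the vertices of $G$ \emph{ordinary}. Let $\Phi$ be the set of lines and common symbols outside $V(G)\cup V(N_0)$, and call these \emph{special}.

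A cell through a special vertex is \emph{plain} if its other two vertices lie in $V(G)\setminus W$. A special symbol has at least $n/(2\lambda^{100})$ plain cells, and a special line which is not heavy has at least $n/3$. A \emph{frame} is a matching $N=N_0\cup\{e_v:v\in\Phi\}$ in which $e_v$ is a plain cell through $v$. The exception is that for a heavy line $v$, we take $e_v$ to be a rare cell of $v$ whose other line is in $V(G)\setminus W$. Frames can be chosen greedily, and $|V(N)|<m:=\lambda^{18}$.

Fix a frame $N$. The surplus of $G-V(N)$ is $q$ plus the number of rare cells in $N$. Let $T_0$ be the set of ordinary vertices of $N$. In Cases A and B, add to $T_0$ enough further symbols from $V(G)\setminus W$ to bring the surplus down to $1$ and $3$ respectively. In Cases C and D the surplus is already $1$ and $2$. Let $\sigma$ be given by Theorem~\ref{tech}(b).

Call $T\subseteq V(G)$ \emph{removable} if it consists of the ordinary vertices of a matching which covers all non-ordinary lines, together with any further symbols. For such $T$, a perfect matching of $G-T$ would yield a full transversal. Therefore
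\begin{equation}\label{star}
\text{no removable $T$ with $|T\triangle T_0|<50$ has }\|\sigma+T_0-T\|_G\le2\lambda.
\end{equation}

We write $x\equiv y$ for $\|x-y\|_G=O(1)$, and \emph{almost all} means all but $O(n^{0.9})$. Each use of $\equiv$ combines a bounded number of earlier ones, so the implied constants stay absolute. We refer to Theorem~\ref{tech}(a) simply as (a).

\subsection{A heavy line or three spare symbols}

\begin{claim}\label{two}
If $T$ is removable, $|T\triangle T_0|\le40$ and $G-T$ has surplus $2$, then $\sigma+T_0-T\equiv2s$ for almost all ordinary symbols $s$.
\end{claim}
\begin{proof}
By (a), there is an injection $\phi$ with $\sigma+T_0-T\equiv s+\phi(s)$ and $s,\phi(s)\notin T$ for almost all $s$. If $s\ne\phi(s)$, then $T+s+\phi(s)$ contradicts \eqref{star}.
\end{proof}

\noindent\textbf{Case A.} By symmetry, let $\ell$ be a row, and let $c$ be the column of $e_\ell$. By (a), there is an injection $\phi$ from almost all ordinary columns to the ordinary symbols with $\sigma+c-c'\equiv\phi(c')$. As $\ell$ is heavy, we can choose $c'$ so that $c',\phi(c')\notin T_0$ and the cell $(\ell,c')$ has a rare symbol not used by $N$. Replacing $e_\ell$ by this cell shows that $T_0-c+c'+\phi(c')$ is removable, contradicting \eqref{star}.

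\medskip
\noindent\textbf{Case B.} Take an ordinary symbol $s_1\notin T_0$. By Claim~\ref{two}, there are distinct ordinary symbols $s_2,s_3\notin T_0\cup\{s_1\}$ with $\sigma-s_1\equiv2s_2\equiv2s_3$. By the same claim, some $s$ satisfies $\sigma-s_2\equiv2s\equiv\sigma-s_3$. So $s_2\equiv s_3$ and $\sigma\equiv s_1+s_2+s_3$, contradicting \eqref{star}.

\subsection{One spare symbol}
We now treat Case C. Let $\tau$ be a vector with $|\tau|\le10$ such that $\tau-s$ is balanced for a symbol $s$. By (a), there are $n-O(n^{0.9})$ cells $(r,c)$, in distinct ordinary rows and distinct ordinary columns, with $\tau+r+c\equiv0$. Discard the rare ones and those with $r$ or $c$ in $W$, and call the remaining set $\Lambda(\tau)$. It does not depend on the frame, and $|\Lambda(\tau)|\ge n-n/\lambda^{98}$ by \eqref{rare}. If $\Lambda(\tau)$ meets $\Lambda(\tau')$, then $\tau\equiv\tau'$. If a cell of $\Lambda(\tau)$ has an ordinary symbol $s$, then $\tau\equiv s$.

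The next two claims show that every special vertex has many equivalent cells. We then use them to choose a better frame.

\begin{claim}\label{symbols}
Let $E$ be a set of cells with the same common symbol $v$, whose rows and columns lie in $V(G)\setminus T_0$. Then $E$ has a subset of size at least $|E|/(2m)$ in which any two cells satisfy $e\equiv e'$.
\end{claim}
\begin{proof}
This is trivial if $v$ is ordinary, so let $v$ be special. For $e\in E$, the set $T_0-e_v+e$ is removable. Put $\tau_e=\sigma+e_v-e$. Every cell of $\Lambda(\tau_e)$ has its symbol in $V(N)$, since any other common symbol $s$ is ordinary, and then $T_0-e_v+e+s$ would contradict \eqref{star}. At most $mn$ cells have a symbol in $V(N)$, so a maximal family of pairwise disjoint sets $\Lambda(\tau_e)$ has at most $2m$ members. Every $\Lambda(\tau_e)$ meets one of them, and the claim follows by pigeonhole.
\end{proof}

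\begin{claim}\label{lines}
Every special line $\ell$ has a set $E_\ell$ of at least $n/(8m^2)$ plain cells, any two of which satisfy $e\equiv e'$.
\end{claim}
\begin{proof}
By symmetry, let $\ell$ be a row. By (a), there is an injection $s\mapsto r(s)$ from almost all ordinary symbols to the ordinary rows with
\[
\sigma+(e_\ell-\ell)-s+r(s)\equiv0.
\]
To a plain cell $e=\{\ell,c,s\}$ associate the cell $\hat e=(r(s),c)$, so that
\begin{equation}\label{hat}
\sigma+e_\ell-e+r(s)+c\equiv0.
\end{equation}
The cells $\hat e$ lie in distinct rows and distinct columns. By \eqref{rare}, for at least $n/4$ choices of $e$, the cell $\hat e$ is defined and common, and $c,s,r(s)\notin T_0$.

For such an $e$, let $v$ be the symbol of $\hat e$. Then $v\ne s$, because $e$ and $\hat e$ are different cells of one column. If $v\notin V(N)$, then $v$ is ordinary, and $T_0-e_\ell+e+v$ is removable and contradicts \eqref{star}, by \eqref{hat}. So $v\in V(N)$, and at least $n/(4m)$ of the cells $\hat e$ have the same symbol. By Claim~\ref{symbols}, at least $n/(8m^2)$ of them are pairwise equivalent. By \eqref{hat}, so are the corresponding cells $e$.
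\end{proof}

Call $\tau$ \emph{absent} if all cells of $\Lambda(\tau)$ have special symbols. Take a maximal family $\tau_1,\dots,\tau_j$ of absent vectors whose sets $\Lambda(\tau_i)$ are pairwise disjoint. Then $j\le2m$. Join $i$ to a special symbol $v$ if $v$ appears in more than $m$ cells of $\Lambda(\tau_i)$. If a set $I$ of indices has $b$ neighbours, then
\[
|I|(n-n/\lambda^{98})\le bn+|I|m^2,
\]
so $b>|I|-1$. By Hall's theorem, the indices have distinct neighbours $v_1,\dots,v_j$.

Greedily choose a new frame $N$ with $e_{v_i}\in\Lambda(\tau_i)$ for all $i$, and with $e_\ell\in E_\ell$ for all special lines $\ell$. Let $T_0$ and $\sigma$ now refer to this frame, so that \eqref{star} holds for them.

Suppose that a cell of $\Lambda(\sigma)$ has an ordinary symbol $s$, so that $\sigma\equiv s$. If $s\notin T_0$, then $T_0+s$ contradicts \eqref{star}. Otherwise $s\in e_\ell$ for a special line $\ell$. Choose $e\in E_\ell$ meeting $V(N)$ only in $\ell$. Then $T_0-e_\ell+e+s$ contradicts \eqref{star}.

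So $\sigma$ is absent, and by maximality $\Lambda(\sigma)$ meets some $\Lambda(\tau_i)$. Let $r,c$ be the row and column of $e_{v_i}$. Then $\sigma+r+c\equiv\tau_i+r+c\equiv0$. Removing $e_{v_i}$ from $N$ shows that $T_0-r-c$ is removable, and this contradicts \eqref{star}. Hence Case C cannot occur.

\subsection{Two spare symbols}
In Case D there are exactly $n+2$ symbols, all common. We show that $L$ is isotopic to some $L_k$.

\medskip
\noindent\emph{The group.} Call an ordinary symbol $s$ \emph{generic} if $s\notin T_0$ and $\sigma\equiv2s$. By Claim~\ref{two}, almost all symbols are generic. Let $x$ be balanced with $|x|=O(1)$. By (a), there are $n-O(n^{0.9})$ pairs of generic symbols with $x\equiv s-s'$. If $\|x\|_G\le\lambda$, then $s=s'$, since otherwise $T_0+s+s'$ contradicts \eqref{star}. So for such vectors, $\|x\|_G\le\lambda$ implies $x\equiv0$.

It follows that $\|x-y\|_G\le\lambda$ is an equivalence relation on bounded balanced vectors, and that it is compatible with addition. Every class contains $n-O(n^{0.9})$ differences of generic symbols. Hence the classes form an abelian group $A$ with $|A|<2n$. As $2s\equiv\sigma\equiv2s'$ for generic $s,s'$, we have $2A=0$.

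Fix an edge of $G$. For an ordinary vertex $v$, let $h(v)\in A$ be the class of $v-v_0$, where $v_0$ is the vertex of this edge in the part of $v$. Extend $h$ linearly. For a bounded balanced $x$, the value $h(x)$ is the class of $x$, so $h(x)=0$ if and only if $x\equiv0$. In particular $h$ vanishes on the edges of $G$, and $h(\sigma)=2h(s)=0$. Extend $h$ to the special vertices by requiring $h(e_v)=0$. Then $h(V(N))=0$, that is, $h(T_0)=h(\Phi)$.

\medskip
\noindent\emph{Every cell has sum zero.} Let $N'$ be a matching which covers $\Phi$ and has $|N\triangle N'|\le7$, and let $T$ be its set of ordinary vertices. Claim~\ref{two} gives $h(T)=h(T_0)$, so $h(V(N'))=0$. Taking $N'=N\setminus\{e_v\}\cup\{e\}$ shows that $h(e)=0$ for every plain cell $e$ that meets $V(N)$ only in its special vertex $v$. Call such cells \emph{fresh}.

Now let $e$ be any cell. Remove from $N$ the at most three cells meeting $e$, add $e$, and greedily cover the exposed special vertices by fresh cells. The resulting $N'$ shows that $h(e)=0$.

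\medskip
\noindent\emph{Distinct symbols have distinct values.} Suppose that $h(v)=h(v')$ for symbols $v\ne v'$. Remove from $N$ the cells containing $v$ or $v'$. Cover the exposed special vertices other than $v,v'$ by fresh cells avoiding $v,v'$, and call the result $N'$. The set $T$ of ordinary vertices in $V(N')\cup\{v,v'\}$ is removable, and $G-T$ has surplus $0$. Moreover,
\[
h(T)=h(V(N'))+h(v)+h(v')-h(\Phi)=h(T_0).
\]
So $\sigma+T_0-T$ is a bounded balanced vector on which $h$ vanishes. Hence $\sigma+T_0-T\equiv0$, contradicting \eqref{star}.

\medskip
\noindent\emph{Conclusion.} The cell $(r,c)$ contains the unique symbol with value $h(r)+h(c)$. As $L$ is Latin, $h$ is also injective on the rows and on the columns. Since $|A|<2n$, every element of $A$ has the form $h(r)+h(c)$. So $h$ maps the symbols bijectively to $A$, and $A\cong\Z_2^k$ with $2^k=n+2$. Thus $L$ is the addition table of $A$ with two rows $a_1,a_2$ and two columns $b_1,b_2$ deleted.

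By Theorem~\ref{tech}(b), $h(V(G)\setminus T_0)=h(\sigma)=0$. Together with $h(V(N))=0$, this shows that the values of all vertices of $L$ sum to zero. The elements of $A$ also sum to zero, so $a_1+a_2=b_1+b_2$. Translating the rows by $a_1$ and the columns by $b_1$, and applying an automorphism of $A$, turns $L$ into $L_k$. This completes the proof of Theorem~\ref{main}.\qed

\section{Concluding remarks}

Theorem~\ref{main} leaves only the arrays with exactly $n$ symbols, and there our method falls short. Theorem~\ref{tech} still applies with $p=0$, and gives a full transversal if $\sigma$ is a short sum of edges, but no spare symbol is available to cancel $\sigma$.

For odd $n$ there is no divisibility obstruction. Let $V$ be the set of all rows, columns and symbols of a Latin square. The sum of all cells is $nV$. For any cell $e$, adding up the cells through each of its three vertices gives $2V+ne$. So $V$ is an integer combination of cells when $n$ is odd. This expression is far too long for our absorber, however. To prove Ryser's conjecture along these lines, one would need to control the almost perfect matching well enough to make $\sigma$ short.

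The restriction to large $n$ in Theorem~\ref{main} cannot simply be dropped. There are arrays of orders $4$, $5$ and $6$ with $n+1$ symbols and no full transversal, whereas every Latin array of order $7$ has one \cite{BHWWW}. It would be interesting to know whether one can take $n_0=7$.

\end{document}
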